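\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{TheoremA}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\osum}{\sideset{}{^\eta}\sum}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}

\title[Non-Ohmic variable range hopping]{Non-Ohmic variable range hopping
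in amorphous media: hydrodynamic limit and Shklovskii's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study electrons that hop with Miller--Abrahams rates and Pauli exclusion
among Poisson distributed states, in dimension $d\ge3$, at any temperature
$T\ge0$ and in an electric field of any fixed strength $s$. We make no mean
field approximation and we do not linearize in the field. We prove that the
mean current has a thermodynamic limit $I_T(s)$, and that under diffusive
rescaling the Fermi level solves a quasilinear equation whose flux is this
function of the local field. We then prove Shklovskii's law with its
constant: $\ln I_T(s)\sim-(\mu_d/s)^{1/(d+1)}$ as $s\to0$ and $T/s\to0$,
where $\mu_d$ is the time constant of the continuum Richardson growth model.
We also show that $-\ln I_T(s)$ has order $(T+s)^{-1/(d+1)}$ across the
crossover to Mott's regime.

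\smallskip\noindent{\em Keywords}: Poisson point process, Mott variable range
hopping, exclusion process, hydrodynamic limit, stochastic homogenization,
nonlinear response, first passage percolation.

\smallskip\noindent{\em AMS 2020 Subject Classification}: 60K35, 60K37, 60G55,
35B27, 82C70.
\end{abstract}

\maketitle

\section{Introduction}

In a strongly disordered solid the electron states are localized, and current
is carried by phonon-assisted hops. The classical description \cite{MA,SE} is
an exclusion process on a random set of pairs $(x,E)$, where $x\in\R^d$ is the
position of a state and $E$ is its energy. At temperature $T$ and in a field
$F$, an electron at $(x,E)$ hops to a vacant state $(x',E')$ with rate
\[
\exp\bigl\{-|x'-x|-T^{-1}\bigl(E'-E-F\cdot(x'-x)\bigr)_+\bigr\}.
\]
Two laws are predicted when the density of states is constant. In a very weak
field the current is linear in $F$, and the conductivity behaves as
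$\exp(-c\,T^{-1/(d+1)})$. This is Mott's law \cite{Mo,AHL}. When the field
dominates the temperature, the electrons draw their energy from the field,
Ohm's law breaks down, and the current behaves as $\exp(-c\,|F|^{-1/(d+1)})$.
This is Shklovskii's law \cite{Sh,PR}. The crossover is usually described by
an effective temperature depending on $T$ and $F$ \cite{MS}.

Most rigorous work replaces this process by a simpler one, in which the Pauli
factors are averaged at equilibrium and the rates become symmetric. For the
resulting random walk, Mott's law was obtained up to constants in
\cite{FSS,FM}, and sharp asymptotics were given in \cite{F3}. The biased walk
in dimension one is studied in \cite{FGS}. Our starting point is the paper
\cite{F1} by Faggionato, later extended in \cite{F2}. It homogenizes the
symmetric walk on a point process and deduces that the associated exclusion
process on a marked Poisson process converges to the heat equation. That
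argument uses duality, which is lost for the true rates. On $\mathbb Z^d$,
with bounded site energies and no field, the true rates give a reversible
non-gradient system, whose hydrodynamic limit is proved in \cite{FMa,Q}.

A field of fixed strength changes the nature of the problem. The local states
carry a current and produce entropy at a positive rate per unit volume. They
are not Gibbs measures and no formula for them is known, so the relative
entropy and non-gradient methods do not apply. For driven attractive systems,
hydrodynamic limits are known in any dimension when the invariant measures are
product measures \cite{Re}, and in dimension one without this information
\cite{BGRS}. We know of no earlier derivation of the nonlinear current--field
relation of hopping conduction, or of Shklovskii's law, from the many-electron
dynamics.

We give both for $d\ge3$. Theorem \ref{teo1} constructs the current--field
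characteristic $I_T$. Theorem \ref{teo2} shows that it is the constitutive law
of the medium: the rescaled Fermi level $h$ solves
\[
\partial_t h+\Div\Bigl(I_T(|F-\nabla h|)\,
\frac{F-\nabla h}{|F-\nabla h|}\Bigr)=0 .
\]
Theorem \ref{teo3} gives Shklovskii's law with its constant, and the order of
$\ln I_T$ in the crossover to Mott's regime.

The proof never identifies a local stationary state. A shear
$(x,E)\mapsto(x,E-p\cdot x)$ preserves the law of the medium and changes the
field by $p$. Hence a system in the field $F$ can be coupled with a tilted
Fermi sea which, in its own coordinates, is flat and feels the field $F-p$. We
average the resulting entropy inequality over the height of the tilted sea,
and find that the mean current is almost monotone in the local field
(Proposition \ref{key}). The error is a negative power of the size of the
system. The reason is that the squared influence of one state is controlled by
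the energy it dissipates, which makes the Fermi surface flat in dimension
$d\ge3$. The power rate yields convergence across scales. It also reduces
Theorem \ref{teo3} to estimates in a finite volume.

Several ingredients are borrowed. Entropy inequalities of Kruzhkov type were
derived from the basic coupling in \cite{Re}. Concentration replaces
subadditivity in the homogenization theory of \cite{AC}. We identify the flux
by Minty's argument \cite{Mi}. The link between strong-field hopping and
directed percolation is due to physicists \cite{NS}, and a related link
between conduction thresholds and interface growth appears in \cite{MW}.
Lemma \ref{slow} adapts a block argument of Kesten \cite{K}. The moving
particle estimate in Section \ref{sec_teo3} is of the kind used in
\cite{SY,Q}.

\section{Notation and setting}

\subsection{The hopping process}
We fix $d\ge3$. For a positive integer $L$ we set $\T_L:=(\R/L\mathbb Z)^d$,
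and $\T:=\T_1$. The environment $\omega$ is a Poisson process of intensity one
on $\T_L\times\R$. Its points are called \emph{sites}. Given two sites
$z=(x,E)$ and $z'=(x',E')$, we write $u$ for the shortest vector representing
$x'-x$, and we set $u_1:=u\cdot e_1$ and $D:=E'-E$. For $T>0$ and $F\in\R^d$
the rate from $z$ to $z'$ is
\begin{equation}\label{rates}
c(z,z'):=\exp\{-|u|-(D-F\cdot u)_+/T\}.
\end{equation}
For $T=0$ it is $e^{-|u|}\one\{D\le F\cdot u\}$.

For a bounded function $g$ on $\T_L$, the \emph{Fermi sea} of profile $g$ is
$\eta^g(z):=\one\{E\le g(x)\}$. A \emph{configuration} is a map
$\eta:\omega\to\{0,1\}$ that differs from $\eta^0$ at finitely many sites,
called its \emph{defects}. We set $\|\eta-\zeta\|:=\sum_z|\eta(z)-\zeta(z)|$.
The pair $(z,z')$ is \emph{open} if $\eta(z)=1$ and $\eta(z')=0$, and
$\sum^\eta$ denotes a sum over open pairs.

Each ordered pair has an independent Poisson clock of rate $c(z,z')$. When the
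clock of an open pair rings, the electron hops from $z$ to $z'$. This defines
a Markov chain $(\eta_t)$ with generator $\cL$, which does not explode (Lemma
\ref{moments}). We write $\E_\omega$ for the expectation given $\omega$, and
$\E$ for the full expectation.

\subsection{Comments on the model}
The energies are spread uniformly over $\R$. This is the constant density of
states assumed in the laws of Mott and Shklovskii. There is no Coulomb
interaction. In physical units, with rates $e^{-2|u|/\xi}$, density of states
$g_0$ and force $s$, the right-hand side of \eqref{shklovskii} below reads
$-(2/\xi)(\mu_d/g_0s)^{1/(d+1)}$.

\subsection{The continuum growth model}\label{sec_growth}
Consider a Poisson process of intensity one on $\R^d\times\R$, with points
$(y,\tau)$. We call $\tau$ the \emph{depth}. For $\theta\in\R$, a
\emph{$\theta$-path} is a finite sequence $(y_k,\tau_k)$ with
$|y_{k+1}-y_k|\le1$ and $\tau_{k+1}-\tau_k\ge\theta$. All its terms are
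Poisson points, except possibly the first one. Let $S_\tau$ be the union of
the balls $B(y,1)$ over the endpoints $(y,\tau')$, with $\tau'\le\tau$, of the
$0$-paths starting from $(0,0)$. This is the continuum Richardson model with
outbursts of radius one. By Deijfen's shape theorem \cite{De}, there is
$\mu_d\in(0,\infty)$ such that for every $\e\in(0,1)$, almost surely,
\begin{equation}\label{shape}
B\bigl(0,(1-\e)\tau/\mu_d\bigr)\subset S_\tau\subset
B\bigl(0,(1+\e)\tau/\mu_d\bigr)\quad\text{for all large }\tau .
\end{equation}

\section{Main results}

\subsection{The current--field characteristic}
Take $F=se_1$ and $\eta_0=\eta^0$. The mean current per unit volume is
\[
I_{T,L}(s):=L^{-d-2}\,\E\bigl[\text{sum of $u_1$ over all hops up to time }
L^2\bigr].
\]
By reflection symmetry $I_{T,L}$ is odd, and the other components of the mean
current vanish. We set $I_T(s):=\liminf_{L\to\infty}I_{T,L}(s)$.

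\begin{TheoremA}\label{teo1}
For every $T\ge0$ the function $I_T$ is finite and nondecreasing, and it is
strictly positive on $(0,\infty)$. For every $M$ there is $C$ such that, with
$\e_L:=CL^{-1/(36d+36)}$,
\begin{equation}\label{rate}
I_T(s-\e_L)-\e_L\le I_{T,L}(s)\le I_T(s+\e_L)+\e_L
\end{equation}
for all large $L$ and all $T,|s|\le M$. In particular $I_{T,L}(s)\to I_T(s)$
at every continuity point of $I_T$.
\end{TheoremA}

\subsection{Hydrodynamic limit}
The function $\Phi(G):=\int_0^{|G|}I_T(s)\,ds$ is convex on $\R^d$. If
$G\ne0$ and $I_T$ is continuous at $|G|$, then its subdifferential
$\partial\Phi(G)$ is the single vector $I_T(|G|)G/|G|$.

\begin{Definition}
A \emph{solution} with initial datum $h_0$ is a continuous function $h$ on
$[0,\infty)\times\T$, Lipschitz in $x$ uniformly in $t$, with $h(0)=h_0$, and
such that for some locally integrable vector field $j$
\begin{equation}\label{pde}
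\partial_th+\Div j=0\ \text{ in distributions},\qquad
j\in\partial\Phi(F-\nabla h)\ \text{ a.e.}
\end{equation}
\end{Definition}

\begin{TheoremA}\label{teo2}
Let $T\ge0$, $F\in\R^d$, and let $h_0:\T\to\R$ be Lipschitz. There is a unique
solution $h$ with initial datum $h_0$. Set $g(x):=Lh_0(x/L)$, and suppose that
$L^{-d-1}\|\eta_0-\eta^g\|\to0$ in probability. Then, for all $t\ge0$ and
$\varphi\in C(\T)$,
\[
L^{-d-1}\sum_{z=(x,E)\in\omega}\varphi(x/L)
\bigl(\eta_{tL^2}(z)-\eta^0(z)\bigr)
\longrightarrow\int_\T\varphi(x)h(t,x)\,dx
\]
in probability as $L\to\infty$, jointly in the environment and the dynamics.
\end{TheoremA}

The hypothesis holds, for example, for the product Fermi--Dirac measure with
chemical potential $g(x)$. We also show that $h$ describes the Fermi surface
itself, and not only the charge (Proposition \ref{flat}).

\subsection{The laws of Shklovskii and Mott}

\begin{TheoremA}\label{teo3}
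The following holds.
\begin{itemize}
\item[(i)] {\bf Shklovskii's law.} As $s\downarrow0$ and $T/s\to0$, the value
$T=0$ being allowed,
\begin{equation}\label{shklovskii}
\ln I_T(s)\sim-(\mu_d/s)^{1/(d+1)} .
\end{equation}
\item[(ii)] {\bf Crossover to Mott's regime.} There are $c_d,C_d>0$ such that,
for every $k\ge1$, if $s>0$, $s\ge T^k$ and $T+s$ is small enough (depending
on $k$), then
\[
c_d\,(T+s)^{-1/(d+1)}\le-\ln I_T(s)\le C_d\,(T+s)^{-1/(d+1)} .
\]
\end{itemize}
\end{TheoremA}

\begin{Remark}
Three questions are left open. We do not prove that $I_T$ is continuous, which
is why \eqref{pde} is an inclusion. We do not prove a sharp constant in Item
(ii). Finally, we do not treat $d=2$, where the variance bound of Lemma
\ref{variance} just fails to give flatness. The finite volume estimates of
Propositions \ref{upper} and \ref{lower} do not use that bound, and their
proofs hold for $d=2$ as well.
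\end{Remark}

\section{Preliminary facts on the dynamics}\label{sec_prel}

We fix $M\ge1$ and a time horizon $t_*\le M$. Unless otherwise stated, we
assume that $T,|F|\le M$, that $t\le t_*L^2$, and that $\eta_0=\eta^g$ with
$g(x)=Lh_0(x/L)$, where $|h_0|\le M$ and $h_0$ is $M$-Lipschitz. Constants
depend only on $d$ and $M$, and $L$ is large. We set
\[
\La:=(\ln L)^2,\qquad A:=L^{d+11},
\]
and we write $X\preceq X'$ if $X\le C\La^CX'$. A quantity is
\emph{negligible} if it is $O(L^{-n})$ for every $n$. We divide $\T_L$ into
unit \emph{cells} $i$. The \emph{column} $i$ is the set of sites whose
position lies in the cell $i$.

\subsection{Moment bounds}
Let $k(z,z'):=e^{-(|u|+|D|)/8M}$. We define the energy, the dissipation and
the perimeter of a configuration as
\[
\cH:=\sum_zE\,(\eta(z)-\eta^0(z)),\qquad
\cD:=\osum e^{-|u|}D_-,\qquad \cP:=\osum k(z,z') .
\]
Note that $\cH$ is the sum of $|E|$ over the defects. From \eqref{rates} we get
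\begin{equation}\label{ratebounds}
\begin{gathered}
c(z,z')\le e^{-|u|/2-D_+/2M},\qquad
c(z,z')D\le-e^{-|u|}D_-+Ck(z,z'),\\
c(z,z')(1+D)^n\le C_nk(z,z')\quad\text{if }D\ge0 .
\end{gathered}
\end{equation}
For the second bound, note that $c(z,z')=e^{-|u|}$ if $D\le-M|u|$, while
$|u|e^{-|u|}\le Ck(z,z')$ if $-M|u|<D<0$. Hence
\begin{equation}\label{LH}
\cL\cH\le-\cD+C\cP .
\end{equation}

Let $K=K(\omega)\ge1$ be the smallest number such that, for all
$l\in\mathbb Z$, each column has at most $K(1+|l|)^{1/2}$ sites with energy in
$[l,l+1)$. A union bound gives $\E K^n\le C_nL^d$. We set
\[
Y:=\cH+K^6L^{d+10},
\]
and we call a function of $(\omega,\eta)$ \emph{tame} if it is bounded by
$CY^C$. An open pair has $E\le\cH$ and $E'\ge-\cH$. Therefore, for all $a>0$
and $n\ge0$,
\begin{equation}\label{tame}
\osum e^{-aD_+}(1+|u|+|D|)^n\quad\text{is tame.}
\end{equation}

\begin{Lemma}\label{moments}
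The chain does not explode, and $\E Y(\eta_t)^n\le C_nL^{(d+10)n+d}$ for all
$n\ge1$. The same bound holds if the hops leaving a set $\{\cH\le h\}$ are
suppressed.
\end{Lemma}

\begin{proof}
A pair that is open in $\eta$ is open in $\eta^0$ or contains a defect. We
have $\cP(\eta^0)\le CK^2L^d$ and $\sum_{z'}k(z,z')\le CK(1+|E|)^{1/2}$. We
treat separately the defects with $|E|\le K^2L^4$ and the other ones, and get
\[
\cP\le CK^6L^{d+8}+CL^{-2}\cH\le CL^{-2}Y .
\]
By \eqref{ratebounds}, the hops with $D>0$ contribute at most
$C_nY^{n-1}\cP\le C_nL^{-2}Y^n$ to $\cL Y^n$. The other hops contribute
negatively. The sublevel sets of $Y$ are finite, and the total rate out of
each configuration is finite by \eqref{tame}. Hence there is no explosion, and
$\E_\omega Y(\eta_t)^n\le e^{C_nt/L^2}Y(\eta_0)^n$. Finally
$Y(\eta_0)\le CK^6L^{d+10}$.
\end{proof}

These bounds justify all uses of Dynkin's formula below.

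\subsection{The basic coupling}
A ring of $(z,z')$ replaces $(\eta(z),\eta(z'))$ by
$(\eta(z)\wedge\eta(z'),\eta(z)\vee\eta(z'))$. This map is monotone and
conserves the number of electrons. Hence, if two configurations $\eta,\zeta$
use the same clocks, a ring does not increase
\begin{equation}\label{contraction}
(\eta-\zeta)_+(z)+(\eta-\zeta)_+(z').
\end{equation}
In particular order is preserved, and $\|\eta_t-\zeta_t\|$ is nonincreasing.

\subsection{Mean charge and mean current}
We define $m(t,x)$ and $\bar\jmath(t,x)$ by requiring, for all
$\varphi\in C(\T_L)$,
\begin{align*}
\int\varphi\,m(t,\cdot)&=\E\sum_z\varphi(x)(\eta_t(z)-\eta^0(z)),\\
\int\varphi\,\bar\jmath(t,\cdot)&=\E\sideset{}{^{\eta_t}}\sum
c(z,z')\,u\int_0^1\varphi(x+au)\,da .
\end{align*}
The measures on the right are absolutely continuous, because they give no mass
to Lebesgue null sets. Dynkin's formula gives
$\partial_tm+\Div\bar\jmath=0$. The rescaled functions are
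\[
h_L(t,x):=L^{-1}m(tL^2,Lx),\qquad j_L(t,x):=\bar\jmath(tL^2,Lx),
\]
and they satisfy $\partial_th_L+\Div j_L=0$ and $h_L(0)=h_0$.

\begin{Lemma}\label{lip}
We have $|h_L|\le M$, and $h_L(t,\cdot)$ is $M$-Lipschitz. If $h_0=0$, then
$h_L=0$ and $j_L$ does not depend on $x$.
\end{Lemma}

\begin{proof}
By the basic coupling, the map $g\mapsto m(t,\cdot)$ is monotone. The law of
$\omega$ and the rates are invariant under translations of $x$ and of $E$.
Hence this map commutes with translations and with the addition of constants.
For $g=0$, the functions $m$ and $\bar\jmath$ are constant in $x$, and $m=0$
because charge is conserved. The two bounds follow from $|g|\le ML$ and
$g(\cdot+y)\le g+M|y|$.
\end{proof}

We will use the following chain rule, which is proved by mollifying in $x$. If
$U$ is continuous and uniformly Lipschitz in $x$, and $\partial_tU+\Div j=0$
with $j\in L^1$, then for $\phi\in C^1$ with compact support in $x$
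\begin{equation}\label{chain}
\Bigl[\int\phi\,\frac{U^2}2\,dx\Bigr]_{t_1}^{t_2}
=\int_{t_1}^{t_2}\!\!\int\Bigl(\partial_t\phi\,\frac{U^2}2
+\nabla(\phi U)\cdot j\Bigr)dx\,dt .
\end{equation}

\section{Typical configurations and the energy estimate}

Let $n_i(v)$ be the number of sites of the column $i$ with energy in $(0,v]$
if $v\ge0$, and minus the number of those with energy in $(v,0]$ if $v<0$.

\begin{Definition}
The pair $(\omega,\eta)$ is \emph{typical} if $Y\le A$ and the following holds
in each column $i$, within the energy range $[-3A,3A]$. Each interval of
length $1$ contains at most $\La$ sites. Each open interval of length $\La$
contains a site. Finally, $|n_i(v)-v|\le\La(1+|v|)^{1/2}$.
\end{Definition}

By Lemma \ref{moments} and Poisson tail bounds, $(\omega,\eta_t)$ is typical
except with negligible probability. We use the average
\[
\la X\ra:=L^{-2}\int_0^{t_*L^2}
\E\bigl[X(\omega,\eta_t)\,\one\{(\omega,\eta_t)\text{ typical}\}\bigr]dt .
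\]
If $X$ is tame, removing the indicator changes $\la X\ra$ by a negligible
amount. We use this without further mention.

An open pair is \emph{short} if $|u|\le\La$ and $D\le\La$, and \emph{long}
otherwise. By \eqref{ratebounds} and \eqref{tame}, in a typical configuration
the total rate of the long pairs is negligible, even with weights polynomial
in $|u|$ and $|D|$. Let $R_z$ be the total rate of the short open pairs that
contain $z$. Let $\bar R_i$ be the sum of $R_z$ over the column $i$.

Let $a_i$ be the highest occupied energy and $b_i$ the lowest vacant energy in
the column $i$. In a typical configuration both lie in $[-2A,2A]$. Let $E_i^+$
and $E_i^-$ be the maximum and the minimum of the numbers $a_{i'},b_{i'}$, over
the cells $i'$ within distance $2\La$ of $i$. We set $W_i:=E_i^+-E_i^-$. Thus
\begin{equation}\label{surface}
\begin{gathered}
\text{a site within distance $2\La$ of the cell $i$ is}\\
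\text{occupied if $E<E_i^-$, and vacant if $E>E_i^+$.}
\end{gathered}
\end{equation}

\begin{Lemma}\label{geometry}
In a typical configuration the following holds.
\begin{itemize}
\item[(i)] $\sum_iW_i^2\preceq\cD+L^d$.
\item[(ii)] If $\rho\preceq1$, the number of open pairs with $|u|\le\La$ and
$|D|\le\rho$ is $\preceq\sum_i(W_i+1)$. In particular
$\cP\preceq\sum_i(W_i+1)$.
\item[(iii)] $\sum_zR_z^2+\sum_i\bar R_i^{4/3}\preceq\cD+L^d$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Let $i,i'$ be equal or adjacent cells, and suppose that
$w:=a_i-b_{i'}\ge6\La$. The column $i$ has at least $w/6\La$ sites in the
middle third of $[b_{i'},a_i]$. Each of them forms an open pair with
$D\le-w/3$ and $|u|\le C$: with the site at energy $a_i$ if it is vacant, and
with the site at energy $b_{i'}$ if it is occupied. These pairs contribute at
least $w^2/C\La$ to $\cD$. Moreover $b_i-a_i\le\La$, since the column has no
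site with energy in $(a_i,b_i)$. It follows that the sums of $(a_i-b_i)^2$ and
of $(a_i-a_{i'})^2$ over adjacent cells are $\preceq\cD+L^d$. Each $W_i$ is at
most a sum of $\preceq1$ such differences.

(ii) If the occupied end of such a pair is in the column $i$, its energy lies
in $[E_i^--\rho,E_i^+]$ by \eqref{surface}. There are $\preceq W_i+1$ such
sites, and each one has $\preceq1$ partners. The pairs with $|u|>\La$ or
$|D|>\La$ give a negligible contribution to $\cP$.

(iii) Let $z$ be occupied; the vacant case is symmetric. Write
$R_z=R_z'+R_z''$, where $R_z'$ comes from the pairs with $D<-1$. We have
$R''_z\preceq1$, so $\sum_z(R_z'')^2\preceq\sum_i(W_i+1)$ by (ii). In
$(R_z')^2$ we order the two partners by energy. Given the lower one $z'$,
there are $\preceq|D|$ choices for the other one. Hence
$\sum_z(R_z')^2\preceq\cD$. Finally, as in (ii), only $\preceq W_i+1$ sites of
the column $i$ have $R_z>0$. By the inequalities of Schwarz and Young,
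\[
\bar R_i^{4/3}\preceq(W_i+1)^{2/3}\Bigl(\sum_{z\text{ in column }i}
R_z^2\Bigr)^{2/3}\le(W_i+1)^2+\sum_{z\text{ in column }i}R_z^2.\qedhere
\]
\end{proof}

\begin{Proposition}\label{energy}
$\bigl\la\cD+\sum_iW_i^2+\sum_zR_z^2+\sum_i\bar R_i^{4/3}\bigr\ra\preceq L^d$.
\end{Proposition}

\begin{proof}
By \eqref{LH} and Lemma \ref{geometry} (i), (ii), a typical configuration
satisfies $\cL\cH\le-\cD/2+\La^CL^d$. Since $\cH\ge0$ and
$\E\cH(\eta_0)=\int g^2/2\le CL^{d+2}$, Dynkin's formula gives
$\la\cD\ra\preceq L^d$. The other bounds follow from Lemma \ref{geometry}.
\end{proof}

By H\"older's inequality, for every measurable $S\subset[0,t_*]$ we get
\begin{equation}\label{jint}
\int_S\int_\T|j_L|\,dx\,dt\preceq|S|^{1/4}+L^{-1}.
\end{equation}

\section{Fluctuations of the Fermi surface}

We use the Poincar\'e inequality and the Mecke formula
\cite[Theorems 18.7 and 4.1]{LP}. For a square integrable function $X$ of a
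Poisson process $\Pi$ with intensity $\nu$, they give
\begin{equation}\label{poincare}
\Var X\le\E\int\bigl(X(\Pi\cup\{y\})-X(\Pi)\bigr)^2\nu(dy)
=\E\sum_{y\in\Pi}\bigl(X(\Pi)-X(\Pi\setminus\{y\})\bigr)^2 .
\end{equation}

\begin{Lemma}\label{variance}
Let $\varphi:\T_L\to[-1,1]$ be measurable, and let
$X:=\sum_z\varphi(x)(\eta_t(z)-\eta^0(z))$. Then $\Var X\preceq L^{d+4}$.
\end{Lemma}

\begin{proof}
We first fix $\omega$ and apply \eqref{poincare} to the clocks. An extra ring
has no effect unless its pair is open. In that case it changes $X$ by at most
$2$, by \eqref{contraction}. So the mean conditional variance is at most four
times the mean number of hops, which is $\preceq L^{d+2}$ by Proposition
\ref{energy}.

Next we apply \eqref{poincare} to $\E_\omega X$. We run the processes on
$\omega$ and on $\omega\setminus\{z\}$ with the same clocks. Let $N_z$ be the
number of hops from or to $z$ made by the first process up to time $t$. The
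number of sites of $\omega\setminus\{z\}$ where the two processes differ is
initially zero. It can increase only at one of these $N_z$ hops, and then by
one. Therefore
\[
|\E_\omega X-\E_{\omega\setminus\{z\}}X|\le2\,\E_\omega N_z
+|\eta^g(z)-\eta^0(z)| .
\]
The squares of the last term have a sum with mean at most $ML^{d+1}$. Let
$\tilde R_z$ be the total rate of all open pairs that contain $z$. Then
$(\E_\omega N_z)^2\le t\int_0^t\E_\omega\tilde R_z(\eta_{t'})^2\,dt'$. Long
pairs are negligible, so Proposition \ref{energy} gives
$\E\sum_z(\E_\omega N_z)^2\preceq L^{d+4}$.
\end{proof}

Let $m_i=m_i(t)$ be the integral of $m(t,\cdot)$ over the cell $i$. We set
\[
\delta_i:=|E_i^+-m_i|+|E_i^--m_i|,\qquad\beta:=\frac1{2d+2}.
\]

\begin{Proposition}\label{flat}
We have $\la\sum_i\delta_i\ra\preceq L^{d+1-\beta}$ and
$\la\|\eta_t-\eta^{m(t,\cdot)}\|\ra\preceq L^{d+1-\beta}$. If $h_0=0$ and
$t_*=1$, then also $\E\|\eta_{L^2}-\eta^0\|\preceq L^{d+1-\beta}$.
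\end{Proposition}

\begin{proof}
Let $q_i$ be the sum of $\eta-\eta^0$ over the column $i$, so that
$\E q_i=m_i$. We have $n_i(b_i)-1\le q_i\le n_i(a_i)$ and $|m_i|\le ML$. In a
typical configuration this gives
\[
|q_i-a_i|\le W_i+1+\La(1+|a_i|+W_i)^{1/2}
\le\tfrac12|a_i-m_i|+C(W_i+\La L^{1/2}).
\]
We tile $\T_L$ by boxes $B$, made of cells, with sides between $\ell$ and
$2\ell$, where $\ell:=\lfloor L^{1-\beta}\rfloor$. The increment of $a_i-m_i$
between $i$ and an adjacent cell is at most $W_i+M$. The discrete $\ell^1$
Poincar\'e inequality in each box gives
\[
\sum_i|a_i-m_i|\le C\ell\sum_i(W_i+1)+\sum_i|a_i-q_i|
+\sum_B\Bigl|\sum_{i\in B}(q_i-m_i)\Bigr| .
\]
We insert the previous bound and absorb the term $\frac12\sum_i|a_i-m_i|$. By
Proposition \ref{energy} and Lemma \ref{variance},
\[
\Bigl\la\sum_i|a_i-m_i|\Bigr\ra\preceq
L^d\bigl(\ell+L^{1/2}+\ell^{-d}L^{d/2+2}\bigr).
\]
Since $d\ge3$, we have $\ell^{-d}L^{d/2+2}\le CL^{1/2+\beta d}=CL^{1-\beta}$.
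The first claim follows, because $\delta_i\le2|a_i-m_i|+2W_i$. In the column
$i$, the configurations $\eta_t$ and $\eta^{m(t,\cdot)}$ differ at
$\preceq\delta_i+1$ sites. This gives the second claim.

If $h_0=0$, let $N(t):=\E\|\eta_t-\eta^0\|$. Coupling with a copy started from
$\eta^0$ at time $t$ shows that $N(t+t')\le N(t)+N(t')$. Hence
$N(L^2)\le2L^{-2}\int_0^{L^2}N(t)\,dt$, and the second claim applies with
$m=0$.
\end{proof}

\section{Comparison with tilted Fermi seas}

We set $J_L(G):=I_{T,L}(|G|)G/|G|$, with $J_L(0):=0$, and $\alpha:=\beta/9$.

\begin{Proposition}\label{key}
Let $L/2\le L'\le2L$, $|G|\le M$, $0\le t_1<t_2\le t_*$, and let
$\varphi\in C^1(\T)$ be nonnegative. Then
\begin{equation}\label{mono}
\int_{t_1}^{t_2}\!\!\int_\T\varphi\,(F-\nabla h_L-G)\cdot
\bigl(j_L-J_{L'}(G)\bigr)\,dx\,dt\ge-C\|\varphi\|_{C^1}L^{-\alpha}.
\end{equation}
\end{Proposition}

\begin{proof}
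By a partition of unity and a translation, we can assume that $\varphi$ is
supported in $B(0,1/20)$ and that $\|\varphi\|_{C^1}\le1$. Choose
$\psi\in C^1_c(0,t_*)$ with $0\le\psi\le1$ and $|\psi'|\le CL^{\beta/2}$, equal
to $\one_{[t_1,t_2]}$ outside a set of measure $CL^{-\beta/2}$. By \eqref{jint}
we have $|J_{L'}(G)|\preceq1$, and replacing $\one_{[t_1,t_2]}$ by $\psi$ in
\eqref{mono} gives an error $\preceq L^{-\beta/8}$. We set
$\phi(t,x):=\psi(t/L^2)\varphi(x/L)$ and $J:=J_{L'}(G)$.

\smallskip\noindent$\bullet$ {\bf The reference process.}
Let $p:=F-G$, let $O$ be a rotation with $OG=|G|e_1$, and let $Q$ be the ball
$B(0,L/10)$. Let $v$ be uniform on $[-2ML,2ML]$ and independent of the process
$\eta$. The map
\[
(x,E)\longmapsto(Ox,\ E-p\cdot x-v)
\]
preserves Lebesgue measure. It sends the sites in $Q\times\R$ to a Poisson
process in a subset of $\T_{L'}\times\R$. We complete the latter independently
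to an environment $\omega'$. Since $D-F\cdot u=(D-p\cdot u)-G\cdot u$, two
sites in $Q\times\R$ have the same rate in $\omega$ with the field $F$ as in
$\omega'$ with the field $|G|e_1$. We give these pairs the same clocks in the
two environments. All other clocks are independent.

Let $\zeta$ be the process on $\omega'$ with the field $|G|e_1$, which is reset
to the flat Fermi sea at the times of $L'^2(\vartheta+\mathbb Z)$. Here
$\vartheta$ is uniform on $[0,1]$ and independent of the rest, and the process
starts at a negative reset time. In its own coordinates $\zeta$ is independent
of $v$. At each time $t\ge0$, the time elapsed since the last reset is uniform
on $[0,L'^2]$. So Propositions \ref{energy} and \ref{flat} apply to $\zeta_t$,
with $m=0$. In the coordinates of $\omega$, the mean current density of
$\zeta_t$ is the constant $J$, and its Fermi sea is $\eta^{p\cdot x+v}$.

\smallskip\noindent$\bullet$ {\bf The entropy inequality.}
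On the sites in $Q\times\R$ let $\xi:=(\eta-\zeta)_+$, and let
$Z_t:=\sum_z\phi(t,x)\xi_t(z)$. Then $Z_0=Z_{t_*L^2}=0$. For a pair $(z,z')$
in $Q\times\R$, let $q(z,z')$ be the increment of $\xi(z')$ that a ring would
cause. Let $\iota_\eta,\iota_\zeta$ be the indicators that the pair is open in
$\eta$ and in $\zeta$. Then $|q|\le\iota_\eta+\iota_\zeta$, and
\begin{equation}\label{q}
q=\begin{cases}\iota_\eta-\iota_\zeta&\text{if $\eta\ge\zeta$ at $z$ and $z'$},\\
0&\text{if $\eta\le\zeta$ at $z$ and $z'$}.\end{cases}
\end{equation}
By \eqref{contraction} and $\phi\ge0$, a ring increases $Z$ by at most
$(\phi(t,x')-\phi(t,x))\,q(z,z')$. A hop between the support of $\phi$ and the
complement of $Q$ is long, so these hops are negligible. There are at most $C$
resets. By the last claim of Proposition \ref{flat}, each one changes $Z$ by
$\preceq L^{d+1-\beta}$ in mean. Dynkin's formula gives
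\begin{equation}\label{kato}
\E\int\Bigl[\sum_z\partial_t\phi\,\xi_t(z)+\sum_{z,z'}c(z,z')
\bigl(\phi(t,x')-\phi(t,x)\bigr)q(z,z')\Bigr]dt\ge-\La^CL^{d+1-\beta}.
\end{equation}

\smallskip\noindent$\bullet$ {\bf The first sum.}
On $Q$ let $w(t,x):=m(t,x)-p\cdot x$. Then $|w|\le2ML$. With $U:=w+2ML$ we have
\[
\mathbb P(v<w)=\frac U{4ML},\qquad \E(w-v)_+=\frac{U^2}{8ML}.
\]
By Proposition \ref{flat} we can replace $\xi_t(z)$ in \eqref{kato} by
$\one\{p\cdot x+v<E\le m(t,x)\}$. Since $|\partial_t\phi|\le CL^{-2+\beta/2}$,
the error is $\preceq L^{d+1-\beta/2}$. After this replacement the first sum
contributes exactly $\iint\partial_t\phi\,U^2/(8ML)$.

\smallskip\noindent$\bullet$ {\bf The second sum.}
Pairs with $|u|>\La$ and non-typical configurations are negligible. Let
$\rho:=L^{1-\beta/2}$. We call a point $x\in Q$ \emph{ambiguous} at time $t$ if
$|w(t,x)-v|\le3\rho$, or if, for one of the two processes, the cell containing
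$x$ has $\delta_i>\rho$. Suppose that $x$ is not ambiguous. By \eqref{surface},
at all sites within distance $\La$ of $x$ we have $\eta\ge\zeta$ if
$v<w(t,x)$, and $\eta\le\zeta$ otherwise. So, by \eqref{q}, the pairs that
start at $x$ satisfy
\begin{equation}\label{q2}
q=\one\{v<w(t,x)\}\,(\iota_\eta-\iota_\zeta).
\end{equation}

By Proposition \ref{flat} and Markov's inequality, the number of cells of
either process that contain an ambiguous point has time-averaged mean
$\preceq L^{d-\beta/2}$. By H\"older's inequality and Proposition
\ref{energy}, the sum of $\bar R_i$ over these cells has time-averaged mean
$\preceq L^{d-\beta/8}$. Moreover $|\phi(t,x')-\phi(t,x)|\le\La/L$. Hence we
can use \eqref{q2} for all pairs, with an error $\preceq L^{d+1-\beta/8}$.

Each of the two processes, in its own coordinates, is independent of $v$. We
treat the terms with $\iota_\eta$ and $\iota_\zeta$ separately and average over
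$v$. This replaces the indicator in \eqref{q2} by $U(t,x)/(4ML)$. We then write
\[
\phi(t,x')-\phi(t,x)=\int_0^1u\cdot\nabla\phi(t,x+au)\,da
\]
and replace $U(t,x)$ by $U(t,x+au)$. Since $U$ is $3M$-Lipschitz, the total
error is $\preceq L^d$. By the definition of the mean current, the second sum
now contributes $\iint U\nabla\phi\cdot(\bar\jmath-J)/(4ML)$.

\smallskip\noindent$\bullet$ {\bf Conclusion.}
We have shown that
\[
\iint\Bigl[\partial_t\phi\,\frac{U^2}2+U\nabla\phi\cdot(\bar\jmath-J)\Bigr]
dx\,dt\ge-\La^CL^{d+2-\beta/8}.
\]
As $J$ is constant, $\partial_tU+\Div(\bar\jmath-J)=0$ in $Q$. By
\eqref{chain}, the left-hand side equals
$-\iint\phi\,\nabla U\cdot(\bar\jmath-J)$. Since $-\nabla U=F-\nabla m-G$,
division by $L^{d+2}$ gives \eqref{mono}.
\end{proof}

\section{Proof of Theorem \ref{teo1}}

We apply Proposition \ref{key} with $h_0=0$, $F=se_1$, $G=s'e_1$, $\varphi=1$
and $[t_1,t_2]=[0,1]$. By Lemma \ref{lip},
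\[
(s-s')\bigl(I_{T,L}(s)-I_{T,L'}(s')\bigr)\ge-CL^{-\alpha}
\qquad\text{for }L/2\le L'\le2L .
\]
In particular, if $s'-s\ge L^{-\alpha/2}$, then
$I_{T,L'}(s')\ge I_{T,L}(s)-CL^{-\alpha/2}$, and the same holds with $L$ and
$L'$ exchanged in the subscripts.

For an arbitrary $L'\ge L$ we chain these bounds along
$L,2L,\dots,2^nL,L'$, where $2^nL\le L'<2^{n+1}L$. The errors form a geometric
series. With $\e_L=CL^{-\alpha/2}$ we get, for $s'-s\ge\e_L$,
\[
I_{T,L'}(s')\ge I_{T,L}(s)-\e_L,\qquad I_{T,L}(s')\ge I_{T,L'}(s)-\e_L .
\]
Letting $L'\to\infty$ gives \eqref{rate}, since $\alpha/2=1/(36d+36)$. As
$I_{T,L}$ is finite, \eqref{rate} shows that $I_T$ is finite and
nondecreasing. Strict positivity is proved at the end of Section
\ref{sec_teo3}. It is not used before. \qed

\section{Proof of Theorem \ref{teo2}}

\noindent$\bullet$ {\bf Uniqueness.}
If $(h,j)$ and $(\tilde h,\tilde\jmath)$ are solutions, then \eqref{chain}
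gives
\[
\tfrac12\|h(t)-\tilde h(t)\|_2^2=\int_0^t\!\!\int\nabla(h-\tilde h)\cdot
(j-\tilde\jmath)\le0,
\]
because $\partial\Phi$ is monotone.

\smallskip\noindent$\bullet$ {\bf Reduction to the mean.}
By \eqref{contraction} we can assume that $\eta_0=\eta^g$. By Lemma
\ref{variance}, the random variable in the statement has variance
$\preceq L^{2-d}$. Its mean is $\int\varphi\,h_L(t)$. So it is enough to show
that, for each $t_*$, every subsequence of $(h_L)$ has a further subsequence
that converges uniformly on $[0,t_*]\times\T$ to a solution.

\smallskip\noindent$\bullet$ {\bf Compactness.}
Let $G_L:=F-\nabla h_L$, which is uniformly bounded. Let $\cS$ be the space of
functions on $[0,t_*]\times\T$ that are piecewise constant in time, with
finitely many pieces and values in $C^1(\T)$. For $\phi\in\cS$ we write
$[f]_\phi:=\iint\phi f$. By \eqref{rate}, the $J_L$ are uniformly bounded on
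bounded sets. We apply Proposition \ref{key} with $M$ enlarged, and choose $G$
of norm $R$ parallel to $[j_L]_\phi$. For $\phi\ge0$ and fixed $R\ge0$ this
gives
\begin{equation}\label{coercive}
R\,\bigl|[j_L]_\phi\bigr|\le[G_L\cdot j_L]_\phi+C_R[1]_\phi+o(1).
\end{equation}
The choice $G=0$ gives $[G_L\cdot j_L]_\phi\ge-o(1)$. The errors depend on
$\phi$ only through its number of pieces and their $C^1$ norms. By
\eqref{chain},
\begin{equation}\label{balance}
[G_L\cdot j_L]_1=F\cdot[j_L]_1+\tfrac12\|h_0\|_2^2-\tfrac12\|h_L(t_*)\|_2^2 .
\end{equation}
Together with \eqref{coercive} for $\phi=1$ and $R=|F|+1$, this bounds
$[G_L\cdot j_L]_1$. If $0\le\phi\le1$, then
$[G_L\cdot j_L]_{1-\phi}\ge-o(1)$. Therefore
\begin{equation}\label{equi}
\bigl|[j_L]_\phi\bigr|\le C/R+C_R[1]_\phi+o(1)\qquad(0\le\phi\le1,\ R\ge1),
\end{equation}
with $C$ independent of $R$.

By \eqref{equi}, the maps $(t,\varphi)\mapsto\int_0^t\int\varphi j_L$ are
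asymptotically equicontinuous on bounded subsets of $[0,t_*]\times C^1(\T)$.
So, along a subsequence, $[j_L]_\phi$ converges for all $\phi\in\cS$. By
\eqref{equi} again, the limit is given by a finite measure, and this measure
has a density $j\in L^1$. The continuity equation and Lemma \ref{lip} then show
that $h_L$ converges uniformly to a function $h$. This function is continuous,
$M$-Lipschitz in $x$, and satisfies $\partial_th+\Div j=0$ and $h(0)=h_0$.

\smallskip\noindent$\bullet$ {\bf Identification of the flux.}
Let $G_\infty:=F-\nabla h$. Then $G_L\to G_\infty$ weakly-$*$ in $L^\infty$.
The identity \eqref{balance} also holds for $(h,j)$, by \eqref{chain}. Hence
$[G_L\cdot j_L]_1\to[G_\infty\cdot j]_1$.

Let $\mathcal C$ be a countable dense set of vectors $G\ne0$ such that $I_T$
is continuous at $|G|$. On $\mathcal C$ we have $J_L\to\nabla\Phi$. Take a
finite partition of unity $(\phi_n)$ in $\cS$, and vectors $G^n\in\mathcal C$.
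We sum \eqref{mono} over $n$. The terms containing $G_L\cdot j_L$ add up to
$[G_L\cdot j_L]_1$, so all terms converge, and
\[
\sum_n\bigl[(G_\infty-G^n)\cdot(j-\nabla\Phi(G^n))\bigr]_{\phi_n}\ge0 .
\]
By dominated convergence, this remains true when the $\phi_n$ are the
indicators of a measurable partition. Fix $G\in\mathcal C$ and a measurable
set $S$. We use the vector $G$ on $S$, and we approximate $G_\infty$ uniformly
on the complement of $S$. It follows that, almost everywhere,
\[
(G-G_\infty)\cdot(\nabla\Phi(G)-j)\ge0\qquad\text{for all }G\in\mathcal C .
\]
At such a point, let $G\to G_\infty$ within $\mathcal C$, with
$(G-G_\infty)/|G-G_\infty|$ tending to a given unit vector $e$. The limit
points of $\nabla\Phi(G)$ lie in $\partial\Phi(G_\infty)$. Hence
$j\cdot e\le\max\{J\cdot e:J\in\partial\Phi(G_\infty)\}$ for every $e$. As
$\partial\Phi(G_\infty)$ is closed and convex, it contains $j$. \qed

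\section{Paths in the growth model}

We need two large deviation estimates in the setting of Section
\ref{sec_growth}. For a path, $\Delta y$ and $\Delta\tau$ denote the total
increments of position and depth.

\begin{Lemma}\label{fast}
Let $\lambda>\mu_d$. There are $\theta,c>0$ such that the following holds for
all large $n$, with probability at least $1-e^{-cn}$. There is a $\theta$-path
from $(0,0)$ that stays over $B(0,2n)$ and ends over $B(ne_1,1)$, at a depth
at most $\lambda n$.
\end{Lemma}

\begin{proof}
Fix $\lambda_0\in(\mu_d,\lambda)$ and $\e>0$. By \eqref{shape}, if $n_0$ is
large, then with probability at least $1-\e$ we have
$B(0,n_0+1)\subset S_{\lambda_0n_0}\subset B(0,Cn_0)$. If $\theta\in(0,1)$ is
small, then with probability at least $1-\e$ the depths of the points in
$B(0,Cn_0)\times[0,\lambda_0n_0]$ differ from each other, and from $0$, by at
least $\theta$.

Take a target in $B(0,n_0+1)$. If both events occur, some $\theta$-path ends
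within distance $1$ of it, at a depth at most $\lambda_0n_0$. In this case we
set $\sigma:=\lambda_0n_0$. Otherwise we start again from the origin and use
only points deeper than $\lambda_0n_0$. We follow a chain of at most $Cn_0$
balls of radius $1/4$, with centres spaced by at most $1/2$ and ending at the
target. In each ball we take the first point that is at least $\theta$ deeper
than the previous one. In this case $\sigma$ is the final depth.

Thus $\sigma$ is a stopping time for the filtration given by the depth. It has
exponential tails, uniformly in the target, and
$\E\sigma\le(\lambda_0+C\e)n_0$. We choose $\e$ with $\lambda_0+C\e<\lambda$,
and repeat the construction for $\lceil n/n_0\rceil$ equally spaced targets on
the segment $[0,ne_1]$. The strong Markov property and Chernoff's bound
conclude the proof.
\end{proof}

\begin{Lemma}\label{slow}
Let $0<\lambda<\mu_d$. There are $\theta,c,C>0$ such that, for all $a\ge0$, the
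following event has probability at most $Ce^{-ca}$. Some $(-\theta)$-path of
Poisson points starts in a given unit cube and has
$\lambda|\Delta y|-\Delta\tau\ge a$.
\end{Lemma}

\begin{proof}
Choose $v>1/\mu_d$ with $\lambda v<1$. We divide $\R^{d+1}$ into blocks of side
$\e n$, with $\e$ small, $n\ge1/\e$ and $\theta\le1$. A block is \emph{good} if
the following two conditions hold.
\begin{itemize}
\item[(a)] Every $0$-path of Poisson points that starts in the block and has
$\Delta\tau\le n$ satisfies $|\Delta y|\le vn$.
\item[(b)] No two points within distance $(v+3)n$ of the block have depths
that differ by at most $\theta$.
\end{itemize}
Both conditions depend only on the points within distance $(v+3)n$ of the
block.

Start the growth model above the centre of the block, at a depth smaller by
$C\e n$. By \eqref{shape}, with probability tending to one as $n\to\infty$, it
covers the projection of the block before reaching the depth of the block.
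Then it reaches all the paths in (a). If $\e$ is small, the outer bound in
\eqref{shape} implies (a). Given $n$, condition (b) has probability tending to
one as $\theta\to0$. So, for fixed small $\e$, the probability $p$ of a bad
block can be made as small as we wish. Any $l$ given distinct blocks are all
bad with probability at most $p^{l/C_\e}$.

Given a $(-\theta)$-path, let $B_0$ be its first block. Having defined $B_k$,
follow the path from its last point in $B_k$, until the position has changed
by more than $vn$ or the depth has changed by more than $n$. Let $B_{k+1}$ be
the block reached at that moment. If the path ends before, we stop. The blocks
$B_0,\dots,B_m$ so obtained are distinct. Let $n\sigma_k$ be the depth of the
centre of $B_{k+1}$ minus that of $B_k$. Then $\sigma_k\ge-3$. If $B_k$ is
good, the portion of path that we followed is a $0$-path by (b), and then
$\sigma_k\ge1-\e$ by (a).

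Choose $\delta>0$ and then $\e\le\delta$ so small that
$\lambda v+C\e\le1-2\delta$. Summing over the portions of the path, we get
\[
\lambda|\Delta y|-\Delta\tau\le Cn+n\sum_{k<m}(1-2\delta-\sigma_k).
\]
Given $B_k$ and $\sigma_k\in\e\mathbb Z$, there are at most $C_\e$ choices for
$B_{k+1}$. We sum over all sequences of blocks. For $b\ge1$ we obtain
\[
\E\sup_{\text{paths}}e^{b(\lambda|\Delta y|-\Delta\tau)/n}\le
Ce^{Cb}\sum_{m\ge0}\Bigl[C_\e\bigl(e^{-b\delta}+p^{1/C_\e}e^{4b}\bigr)\Bigr]^m .
\]
The series converges if we take first $b$ large and then $p$ small. Markov's
inequality concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{teo3}}\label{sec_teo3}

In this section $F=se_1$, $h_0=0$ and $t_*=1$. The large parameter $r$ plays
the role of the hopping length, and
\[
L:=\lceil e^{r^2}\rceil .
\]
Then $\La\sim r^4$, so the factors hidden in $\preceq$ are powers of $r$. The
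error $\e_L$ in \eqref{rate} is smaller than $e^{-Cr}$ for every $C$, once $r$
is large. Constants may now depend on the parameters $\lambda$ and $k$ below.

Over a ball of radius less than $L/4$ we use coordinates $x$ centred in the
ball, and we set $V(z):=E-sx_1$. In the coordinates $(x,V)$ the sites still
form a Poisson process of intensity one. The \emph{drop} of a pair is
$\Delta:=su_1-D=V(z)-V(z')$.

\subsection{Upper bound}

\begin{Proposition}\label{upper}
Let $0<\lambda<\mu_d$. There is $\theta>0$ such that, if $r$ is large,
$0\le s\le\lambda r^{-d-1}$ and $T\le\theta r^{-d-1}$, then
$I_{T,L}(s)\le r^Ce^{-r}$.
\end{Proposition}

\begin{proof}
Choose $\delta>0$ with $\lambda+2\delta<\mu_d$. Let $\theta$ be given by Lemma
\ref{slow} for $\lambda+2\delta$, and set $\delta':=\delta r^{-d-1}$. A pair is
\emph{fast} if $|u|\le r$ and $\Delta\ge-Tr$. Any other pair has rate at most
$e^{-r}$. We claim that, except with negligible probability, every chain of
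fast pairs through sites with $|E|\le2A$ satisfies
\begin{equation}\label{chainbound}
\sum(D+\delta'u_1)\le r^5,
\end{equation}
where the sum runs over the pairs of the chain.

In the coordinates $y=x/r$, $\tau=-r^dV$ the sites have intensity one, and a
chain of fast pairs is a $(-\theta)$-path. Moreover $r^d\sum(D+\delta'u_1)$ is
at most $(\lambda+\delta)|\Delta y|-\Delta\tau$. We cut the chain each time its
position $y$ has moved by more than $r^6$ since the previous cut. Each piece
lies over a ball of radius less than $L/4$. By Lemma \ref{slow} and a union
bound over $L^C$ starting cubes, all possible pieces satisfy
$(\lambda+2\delta)|\Delta y|-\Delta\tau\le r^5$, except with negligible
probability. Then each complete piece gives a negative contribution, and the
last piece contributes at most $r^5$. This proves the claim.

Let $\chi(z)\in[0,r^5]$ be the supremum of the sum in \eqref{chainbound} over
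the chains that start at $z$, the empty chain included. We set $\chi(z):=0$ if
$|E|>2A$, and $\chi\equiv0$ on the exceptional event. Outside this event, every
fast open pair of a typical configuration satisfies
\[
D+\delta'u_1+\chi(z')-\chi(z)\le0 .
\]
Let $\mathcal U:=\cH+\sum_z\chi(z)(\eta(z)-\eta^0(z))$. In a typical
configuration we get
\[
\cL\,\mathcal U+\delta'\osum c(z,z')u_1\le
\sideset{}{^\eta}\sum_{\text{not fast}}c(z,z')\,(D+\delta'u_1+r^5)_+ .
\]
Long pairs are negligible. A short pair with a nonzero term has
$|D|\le2r^5$. By Lemma \ref{geometry} (ii) and Proposition \ref{energy}, the
average of the right-hand side is at most $r^Ce^{-r}L^d$. Finally
$\mathcal U(\eta_0)=0$, and
$\mathcal U\ge-r^5\#\{z:-r^5\le E\le0\}$. Dynkin's formula gives
$\delta'I_{T,L}(s)\le r^Ce^{-r}+r^{10}L^{-2}$.
\end{proof}

\subsection{Entropy production}
Let $T>0$, and let $\pi_t$ be the law of $\eta_t$ given $\omega$. If $\eta'$
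is obtained from $\eta$ by the hop $(z,z')$, we set $Q:=\pi_t(\eta)c(z,z')$
and $\check Q:=\pi_t(\eta')c(z',z)$. Let $\Psi(a,b):=a\ln(a/b)-a+b$. For all
$\kappa\in\R$,
\begin{equation}\label{Psi}
\Psi(a,b)\ge(\sqrt a-\sqrt b)^2,\qquad\Psi(a,b)\ge\kappa a-e^\kappa b .
\end{equation}
Let $\Sigma_t$ be the sum of $\Psi(Q,\check Q)$ over all $\eta$ and all open
pairs, and let $\bar\Sigma:=L^{-2}\int_0^{L^2}\E\Sigma_t\,dt$.

\begin{Lemma}\label{entropy}
If $T>0$, then $T\bar\Sigma\le sL^dI_{T,L}(s)+CL^{d-2}$. If $T=0$, then
$\la\sum^\eta c(z,z')\Delta\ra\le sL^dI_{T,L}(s)$.
\end{Lemma}

\begin{proof}
For $T=0$, apply Dynkin's formula to $\cH\ge0$, and recall that $\Delta\ge0$
for all hops. For $T>0$, we first restrict the chain to the finite set
$\{\cH\le h\}$. Let
$\mathcal F_t:=\sum_\eta\pi_t(\eta)(\cH(\eta)+T\ln\pi_t(\eta))$. Since
$c(z,z')/c(z',z)=e^{\Delta/T}$,
\[
\mathcal F_t'=\sum Q\Bigl(D+T\ln\frac{\pi_t(\eta')}{\pi_t(\eta)}\Bigr)
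=s\sum Q\,u_1-T\Sigma_t .
\]
Moreover $\mathcal F_0=0$ and
$\mathcal F_t\ge-T\sum_z\ln(1+e^{-|E|/T})$, and the last sum has mean at most
$2TL^d$. We integrate in time and let $h\to\infty$, using Lemma \ref{moments}
for the current and Fatou's lemma for $\Sigma_t$.
\end{proof}

\subsection{Lower bounds}

\begin{Proposition}\label{lower}
The following holds.
\begin{itemize}
\item[(i)] Let $\lambda>\mu_d$. If $r$ is large,
$\lambda r^{-d-1}\le s\le M$ and $T\le\min(M,s\sqrt r)$, then
$I_{T,L}(s)\ge r^{-C}e^{-r}$.
\item[(ii)] Let $k\ge1$. If $r$ is large, $T=5r^{-d-1}$ and
$r^{-k}\le s\le1$, then $I_{T,L}(s)\ge e^{-C_dr}$, where $C_d$ depends only
on $d$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $N:=\lceil r^b\rceil$, with $b$ a large constant, and write
$i^*:=i+Ne_1$. In both cases we will construct, outside an event of negligible
probability, a \emph{route} for each cell $i$ and each integer $l$ with
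$|l|\le3A$. A route is a sequence of distinct sites $z_0,\dots,z_n$ that
depends only on $\omega$ and has the following properties.
\begin{itemize}
\item[(R1)] All its sites are within distance $CN$ of the cell $i$, and have
energy within $CN$ of $l$.
\item[(R2)] $z_0$ is within distance $\La$ of the cell $i$, and has energy at
most $l$.
\item[(R3)] $z_n$ is within distance $\La$ of the cell $i^*$, and has energy
at least $l+csN$. Here $c>0$ does not depend on $b$.
\end{itemize}
By (R1), each site belongs to at most $r^C$ routes.

A route is \emph{loaded} if $z_0$ is occupied and $z_n$ is vacant. By
\eqref{surface}, in a typical configuration this is the case whenever
$E^+_{i^*}-csN<l<E_i^-$. Since $\sum_iE^+_{i^*}=\sum_iE_i^+$, the number $\cN$
of loaded routes is at least $csNL^d-\sum_i(W_i+1)$. As $s$ is at least a
fixed negative power of $r$, Proposition \ref{energy} allows us to fix $b$ so
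that
\begin{equation}\label{loaded}
\la\cN\ra\ge L^d .
\end{equation}

\smallskip\noindent$\bullet$ {\bf Item (i).}
We use the coordinates $y=x/r$ and $\tau=-\lambda V/(sr)$. In them the sites
have intensity $sr^{d+1}/\lambda\ge1$, so they contain a Poisson process of
intensity one. Fix $\lambda_1\in(\mu_d,\lambda)$. We apply Lemma \ref{fast}
with $\lambda_1$ and $n=N/r$, starting from the centre of the cell $i$ at
energy $l-sr$, and we discard the starting point. The first site has energy at
most $l$. The last one has energy at least
$l+(1-\lambda_1/\lambda)sN-2sr$. A union bound gives all the routes. Their
consecutive pairs are \emph{steep}, by which we mean that
\[
|u|\le r,\qquad\Delta\ge\Delta_0:=\theta sr/\lambda .
\]

A loaded route contains an open steep pair. So, by \eqref{loaded}, the number
$\cN_1$ of open steep pairs satisfies $\la\cN_1\ra\ge r^{-C}L^d$. A steep pair
has rate $e^{-|u|}\ge e^{-r}$. If $T=0$, Lemma \ref{entropy} gives
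$sL^dI_{T,L}(s)\ge\Delta_0e^{-r}\la\cN_1\ra$, and we are done.

If $T>0$, we keep only the steep pairs in $\Sigma_t$, and multiply their terms
by $e^{|u|-r}\le1$. By \eqref{Psi} with $\kappa=\Delta_0/2T$,
\[
T\Sigma_t\ge e^{-r}\,\E_\omega\bigl[\tfrac12\Delta_0\,\cN_1-T\cN_2\bigr],
\qquad\cN_2:=\sum e^{(\Delta_0/2-\Delta)/T},
\]
where the last sum runs over the steep pairs whose reverse pair is open. The
terms with $\Delta>\La$ are negligible by \eqref{tame}. The other terms are at
most $e^{-\Delta_0/2T}\le e^{-\theta\sqrt r/2\lambda}$, and we count them by
Lemma \ref{geometry} (ii). Hence
$\la\cN_2\ra\le r^Ce^{-\theta\sqrt r/2\lambda}L^d$. It follows that
$T\bar\Sigma\ge r^{-C}e^{-r}L^d$, and Lemma \ref{entropy} concludes.

\smallskip\noindent$\bullet$ {\bf Item (ii).}
Consider a planar array of cubes of side $r$, with $\lceil N/r\rceil$ cubes in
the direction $e_1$ and $\lceil r^{5/2}\rceil$ cubes in the direction $e_2$. We
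place its corner at the centre of the cell $i$, and set $v:=l-4r$. A cube is
\emph{useful} if it contains the position of a site with $V\in[v,v+Tr)$ and of
a site with $V\in[v+2Tr,v+3Tr)$. The cubes are independent, and each one is
useful with probability at least $1-2e^{-5}$.

If no path of adjacent useful cubes crosses the array in the direction $e_1$,
then a $*$-connected path of other cubes crosses it in the direction $e_2$.
This has probability at most $N(16e^{-5})^{r^{5/2}}$, which is negligible.
Given a self-avoiding crossing, we take a site of the upper layer in its first
cube, and a site of the lower layer in each of the following ones. This is a
route with $n\le r^C$. Its steps have length at most $2\sqrt d\,r$, all its
values of $V$ lie within $3Tr$ of each other, and $V(z_0)-V(z_n)\ge Tr$. In
particular its consecutive pairs have rate at least $e^{-C_dr}$.

Fix a route and a time $t$. We set
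\[
\varrho(\eta):=\exp\Bigl\{-T^{-1}\sum_{j=0}^nV(z_j)\eta(z_j)\Bigr\},\qquad
f:=\sqrt{\pi_t/\varrho}.
\]
For a hop from $\eta$ to $\eta'$ along the route, detailed balance gives
\begin{equation}\label{db}
(\sqrt Q-\sqrt{\check Q})^2=\varrho(\eta)\,c(z_j,z_{j+1})\,
(f(\eta)-f(\eta'))^2 .
\end{equation}
Suppose that the route is loaded in $\eta$. Let $\eta^*$ be obtained by moving
the electron from $z_0$ to $z_n$. Then $\varrho(\eta)\le e^{-r}\varrho(\eta^*)$,
and therefore
\begin{equation}\label{split}
\pi_t(\eta)\le2\varrho(\eta)(f(\eta)-f(\eta^*))^2+2e^{-r}\pi_t(\eta^*).
\end{equation}

We go from $\eta$ to $\eta^*$ as follows. Let $j_0:=0$, and let
$j_1<\dots<j_m=n$ be the vacant indices of $\eta$. For $a=0,\dots,m-1$ in turn,
we shift by one step the electrons with indices in $[j_a,j_{a+1})$, starting
from the front. Each pair $(z_j,z_{j+1})$ is used exactly once. Just before it
is used, the configuration is obtained from $\eta$ by removing the electron at
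$z_0$, adding electrons at $z_{j_a}$ and $z_{j_{a+1}}$, and removing one at
$z_{j+1}$. So its weight $\varrho$ is at least $e^{-6r}\varrho(\eta)$. Given
$j$ and this configuration, there are at most $(n+1)^2$ possibilities for
$\eta$. By the Schwarz inequality, \eqref{db} and \eqref{Psi}, the sum over
$\eta$ of the first term on the right of \eqref{split} is at most
$r^Ce^{C_dr}$ times the contribution to $\Sigma_t$ of the pairs of the route.

We sum \eqref{split} over $\eta$ and over the routes, and take averages. By
\eqref{loaded},
\[
L^d\le r^Ce^{C_dr}\,\bar\Sigma+2e^{-r}\la\cN^*\ra+1,
\]
where $\cN^*$ is the number of routes with $z_0$ vacant and $z_n$ occupied.
Such a route has $E_i^-\le l\le E^+_{i^*}$. The intervals $[E^-_i,E^+_i]$ of
adjacent cells overlap, so $\cN^*\le L^d+(N+1)\sum_iW_i$ and
$\la\cN^*\ra\le r^CL^d$. Hence $\bar\Sigma\ge r^{-C}e^{-C_dr}L^d$. Lemma
\ref{entropy} gives the claim, after increasing $C_d$.
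\end{proof}

\subsection{Conclusion}
By \eqref{rate},
\[
I_{T,L}(s-\e_L)-\e_L\le I_T(s)\le I_{T,L}(s+\e_L)+\e_L .
\]

We prove Theorem \ref{teo3} (i). Fix $\lambda<\lambda'<\mu_d$, with
$\lambda>0$, and let $r:=(\lambda/s)^{1/(d+1)}$. Then
$Tr^{d+1}=\lambda T/s\to0$, and $s+\e_L\le\lambda'r^{-d-1}$ for small $s$. So
Proposition \ref{upper} gives $I_T(s)\le r^Ce^{-r}$. If instead
$\lambda>\lambda'>\mu_d$, then Proposition \ref{lower} (i) gives
$I_T(s)\ge r^{-C}e^{-r}$. Letting $\lambda\to\mu_d$ proves \eqref{shklovskii}.

We prove Theorem \ref{teo3} (ii). Let $\theta$ be given by Proposition
\ref{upper} for $\lambda=\mu_d/2$. The upper bound on $I_T(s)$ follows from
that proposition with $r^{d+1}:=\min(\theta,\mu_d/4)/(T+s)$. If $T\le s$, the
lower bound follows from Proposition \ref{lower} (i) with
$r^{d+1}:=2\mu_d/s$. If $T^k\le s\le T$, it follows from Proposition
\ref{lower} (ii) with $r^{d+1}:=5/T$.

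Finally, fix $T\ge0$ and $s>0$. The hypotheses of Proposition \ref{lower} (i)
hold at the field $s-\e_L$ for all large $r$. Hence
$I_T(s)\ge r^{-C}e^{-r}-\e_L>0$, which completes the proof of Theorem
\ref{teo1}. \qed

\end{document}
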